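\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}[1]{\langle #1\rangle}
\newcommand{\db}{\bar\partial}
\newcommand{\E}{\mathcal{E}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{A contact sphere theorem for Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a lower bound on Ricci curvature is enough to recognize the standard contact 3--sphere. Specifically, if a contact 3--manifold has a complete compatible metric with rotation speed $\theta'$ and $\Ric\geq\theta'^2/18$, which is one ninth of the value for the round sphere, then its universal cover is the standard tight sphere. No upper curvature bound is needed, sectional curvatures may be negative, and the contact sphere theorems of Etnyre--Komendarczyk--Massot and Ge--Huang are special cases. We also describe overtwisted spheres whose Ricci curvature is almost nonnegative.
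\end{abstract}

\maketitle

\section{Introduction}

The 3--sphere carries infinitely many contact structures. All but one are overtwisted, meaning that some embedded disk is tangent to the contact planes along its boundary. The remaining, tight, one is the standard structure $\xi_{\rm std}$ \cite{El}. This paper is about recognizing $\xi_{\rm std}$ from the curvature of a metric.

Following \cite{CH,EKM}, a metric $g$ is \emph{compatible} with a contact structure $\xi$ if $\xi$ has a contact form $\alpha$ of unit length such that $*d\alpha=\theta'\alpha$ for a constant $\theta'>0$, the \emph{rotation speed}. Etnyre, Komendarczyk and Massot \cite{EKM} proved that a closed contact 3--manifold with a compatible metric of $4/9$-pinched positive sectional curvature is covered by $(S^3,\xi_{\rm std})$. Ge and Huang \cite{GH} lowered the constant to $1/4$. Both proofs cover the manifold by two balls, and both need the upper curvature bound, through Klingenberg's injectivity radius estimate.

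For the underlying manifold much less is required: by Hamilton's theorem \cite{Ha}, positive Ricci curvature suffices. Whether Ricci curvature also controls the contact structure was asked in \cite[Section~6.2]{EKM}, and Hozoori \cite{Ho} conjectured that $\Ric>0$ does. Our main result is a sphere theorem whose only curvature hypothesis is a lower Ricci bound.

\begin{theorem}[Ricci sphere theorem]\label{thm:main}
Let $(M,\xi)$ be a connected contact 3--manifold and let $g$ be a complete compatible metric with rotation speed $\theta'$. If
\[
\Ric\geq\frac{\theta'^2}{18}\,g,
\]
then the universal cover of $(M,\xi)$ is contactomorphic to $(S^3,\xi_{\rm std})$. In particular $\xi$ is universally tight.
\end{theorem}

The hypothesis is scale invariant, and the round sphere has $\Ric=\frac12\theta'^2g$. The hypothesis allows arbitrarily large curvature, arbitrarily small injectivity radius and some negative sectional curvature. It is also implied by $1/4$-pinching (Proposition~\ref{prop:pinch}), so Theorem~\ref{thm:main} contains the sphere theorems of \cite{EKM,GH}.

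We do not prove the conjecture that $\Ric>0$ suffices, and we do not expect $1/18$ to be optimal. The best constant cannot be negative, however.

\begin{theorem}\label{thm:examples}
For every $\varepsilon>0$ there is an overtwisted contact structure on $S^3$ with a compatible metric satisfying $\Ric\geq-\varepsilon\theta'^2g$.
\end{theorem}

Nor can the requirement that $\alpha$ have constant length be dropped, since the round sphere has overtwisted curl eigenfields \cite{PS}.

The proof of Theorem~\ref{thm:main} uses gauge theory. We attach a symplectic cap to the negative half of the symplectization of $M$ and study a variant of the Seiberg--Witten equations on the resulting 4--manifold. If $\xi$ is overtwisted, the cap can be chosen so that the algebraic count of solutions is zero. On the other hand we show that there is exactly one solution, and that it is regular. The model for the second step is Taubes' argument for closed symplectic manifolds \cite{Ta}, which Kronheimer and Mrowka \cite{KM97} extended to the positive half of a symplectization. There a large multiple of the symplectic form dominates all curvature terms. On the negative half the symplectic form decays, and the geometry of $M$ has to supply the positivity.

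To obtain it from a lower Ricci bound, we use a Dirac operator which is not that of $g$: its symbol is distorted by the Lie derivative of $g$ along the Reeb field. The error this creates is an off-diagonal entry of the Ricci tensor, and so is controlled by the diagonal entries. Regularity of the solution comes from a spectral gap for the curl operator, distorted in the same way. A link between monopoles, Ricci curvature and the spectrum on coexact 1--forms was found earlier by Lin \cite{Lin}. For monopole equations on pseudohermitian manifolds see \cite{Cheng}, and for sub-Riemannian tightness estimates see \cite{ABBR}.

\medskip
\noindent\emph{Outline:} Section~\ref{S:metrics} collects formulas for compatible metrics. The Ricci bound is used in Section~\ref{S:curl}, for the spectral gap, and in Section~\ref{S:weitz}, for the positivity of a Weitzenb\"ock formula. Section~\ref{S:count} counts solutions. Section~\ref{S:proof} proves Theorem~\ref{thm:main} and compares it with pinching. Section~\ref{S:examples} contains examples and the proof of Theorem~\ref{thm:examples}.

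\section{Compatible metrics}\label{S:metrics}

In this section we write the curvature of a compatible metric in complex notation. The formulas are classical in other forms, see \cite{Blair,CH}. From now on $g$ is scaled so that $\theta'=2$.

\subsection{Torsion and Ricci curvature}
The Reeb field $R$ of $\alpha$ is a unit normal to $\xi$, and it is geodesic and divergence free \cite[Section~2]{EKM}. If $e_1,e_2$ is an oriented orthonormal frame of $\xi$, then $d\alpha=2e^1\wedge e^2$ and $\vol=\alpha\wedge e^1\wedge e^2$. We identify vectors with 1--forms using $g$.

Regard $\xi$ as a Hermitian line bundle with $ie_1=e_2$. Conjugation maps its tensor power $\xi^n$ to $\xi^{-n}$, and we write $\g{u,v}=\re(\bar uv)$. Projecting the Levi-Civita connection gives a connection $\nabla$ on $\xi$. We denote its curvature by $-i\Omega$ and set $\sigma=\Omega(e_1,e_2)$. The operators
\[
\partial=\nabla_{e_1}-i\nabla_{e_2},\qquad \db=\nabla_{e_1}+i\nabla_{e_2},\qquad T=-i\nabla_R
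\]
send sections of $\xi^n$ to sections of $\xi^{n-1}$, $\xi^{n+1}$ and $\xi^n$. The formal adjoint of $\db$ is $-\partial$, and $T$ is formally self-adjoint.

The endomorphism $AX=\nabla_XR$ of $\xi$ is trace free with skew part $i$. Hence
\[
AX=i(X-\tau\bar X)
\]
for a section $\tau$ of $\xi^2$, the \emph{torsion}. We set $\lambda=|\tau|$.

\begin{lemma}\label{lem:ricci}
For $X\in\xi$ we have
\begin{gather*}
\Ric(R,R)=2-2\lambda^2,\qquad \Ric(R,X)=\im(\bar X\partial\tau),\\
\Ric(X,X)=\sigma|X|^2-\g{T\tau,X^2}.
\end{gather*}
\end{lemma}

\begin{proof}
We have $A^2=\lambda^2-1$ and $(\nabla_RA)X=(T\tau)\bar X$. The Jacobi operator of the geodesic field $R$ is $-\nabla_RA-A^2$, so $\sec(X,R)=1-\lambda^2-\g{T\tau,X^2}$ for unit $X$. The Gauss equation for $\xi\subset TM$ reads $\sigma=\sec(\xi)+\det A=\sec(\xi)+1-\lambda^2$. These give the first and third formulas. The Codazzi equation gives $\Ric(R,X)=\sum_j\g{(\nabla_{e_j}A)X,e_j}=\re(-i\bar X\partial\tau)$.
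\end{proof}

With our normalization, the hypothesis of Theorem~\ref{thm:main} is
\begin{equation}\label{eq:hyp}
\Ric_0:=\Ric-\tfrac29\,g\geq0.
\end{equation}

\begin{lemma}\label{lem:cs}
If \eqref{eq:hyp} holds, then $\lambda^2\leq8/9$, and for $X\in\xi$ and $0\leq t\leq1$,
\[
\frac{\Ric(R,X)^2}{1-t^2\lambda^2}\leq\frac{16}9\Ric_0(X,X).
\]
\end{lemma}

\begin{proof}
We have $0\leq\Ric_0(R,R)=\frac{16}9-2\lambda^2\leq\frac{16}9(1-t^2\lambda^2)$. Now apply the Cauchy--Schwarz inequality to $\Ric_0$.
\end{proof}

\subsection{Integration by parts}
The identities $\alpha([e_1,e_2])=-2$ and $[R,X]=\nabla_RX-AX$ give the commutators
\begin{equation}\label{eq:comm}
[\partial,\db]=4T+2\sigma\ \text{ on sections of $\xi$},\qquad [T,\db]=\db+\tau\partial\ \text{ on functions}.
\end{equation}

\begin{lemma}\label{lem:parts}
Let $M$ be closed, $u$ a real function and $\eta$ a section of $\xi$. Set $y=-i\db u$ and $\eta^*=\tau\bar\eta$. The following functions have integral zero:
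\begin{align*}
I_1&=|\db\eta|^2-|\partial\eta|^2+4\g{\eta,T\eta}+2\sigma|\eta|^2,\\
I_2&=\g{y,T\eta-\eta+\eta^*}-(Ru)\re\partial\eta,\\
I_3&=\g{T\tau,\eta^2}-2\g{\eta^*,T\eta},\\
I_4(X)&=u\im\partial X-\g{y,X}\quad\text{for any section $X$ of $\xi$}.
\end{align*}
\end{lemma}

\begin{proof}
For $I_1$, apply the first commutator to $\eta$ and pair with $\eta$. The second commutator gives $Ty=-\db(Ru)+y-\tau\bar y$, and pairing with $\eta$ gives $I_2$. The last two follow from $T^*=T$ and $\db^*=-\partial$.
\end{proof}

\section{A spectral gap for curl}\label{S:curl}

In this section and the next two, $M$ is closed and connected and \eqref{eq:hyp} holds. In particular $b_1(M)=0$.

For $0\leq t\leq1$ define a symmetric endomorphism of $TM$ by
\[
c_t(uR+X)=2uR+X+t\tau\bar X\qquad(X\in\xi).
\]
Its eigenvalues $2$ and $1\pm t\lambda$ lie in $(0,2]$. The operator $L_t=c_t^{-1}\curl$ is self-adjoint for the inner product $\int\g{c_t\,\cdot,\cdot}$. Its kernel consists of the gradients. On their orthogonal complement it has discrete spectrum and smooth eigenfields. Its least positive eigenvalue $m_1(t)$ is given by
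\begin{equation}\label{eq:rayleigh}
\frac1{m_1(t)}=\sup_\beta\frac{\int\g{\beta,\curl\beta}}{\int\g{c_t^{-1}\curl\beta,\curl\beta}},
\end{equation}
where $\beta$ may be taken to run over nonzero divergence free fields. Thus $m_1$ is continuous.

\begin{proposition}\label{prop:gap}
We have $m_1(3/4)>1/2$.
\end{proposition}

\begin{proof}
We start from the estimate of Gallot and Meyer \cite{GM}. For divergence free $\beta$, Bochner's formula gives
\[
\|\curl\beta\|^2=\|\nabla\beta\|^2+\int\Ric(\beta,\beta)\geq\tfrac12\|\curl\beta\|^2+\tfrac29\|\beta\|^2.
\]
So $\|\beta\|\leq\frac32\|\curl\beta\|$, and \eqref{eq:rayleigh} yields $m_1(t)\geq1/3$ for all $t$.

For $0\leq\gamma\leq1/3$ put
\begin{gather*}
m=\frac{1-\gamma}2,\qquad m'=\frac{1+\gamma}2,\qquad k=\frac{4\gamma}3,\\
t=\frac{3-5\gamma}{4(1-\gamma)},\qquad t'=\frac{3+5\gamma}{4(1+\gamma)}.
\end{gather*}
Then $t,t'\in[0,1]$, and one checks that
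\begin{equation}\label{eq:numbers}
\begin{aligned}
1-tm&=\tfrac54m',&\qquad \tfrac{16}9t^2&\leq1-k,\\
1-t'm'&=\tfrac54m,& \tfrac{16}9t'^2&\leq1+k.
\end{aligned}
\end{equation}
We claim that $m$ is never an eigenvalue of $L_t$. The proposition follows: $m_1(t)-m$ is then a nowhere zero continuous function of $\gamma$ which is nonnegative at $\gamma=1/3$, hence positive at $\gamma=0$.

Suppose $\curl\beta=mc_t\beta$, where $\beta=uR+\eta$ and $\eta\in\xi$. We use the notation of Lemma~\ref{lem:parts}. We have $d\beta(e_1,e_2)=2u+\im\partial\eta$ and $\iota_Rd\beta=\nabla_R\eta-i(\eta+\eta^*)-\db u$. So the two components of the equation, together with $\operatorname{div}(c_t\beta)=0$, read
\begin{equation}\label{eq:eigen}
\begin{gathered}
\im\partial\eta=-2m'u,\qquad y=T\eta-m'(\eta+\tfrac54\eta^*),\\
2Ru=-\re\partial(\eta+t\eta^*).
\end{gathered}
\end{equation}
The function $I_1+4I_2-2kI_3+4m'I_4(t'\eta^*-\eta)$ has integral zero. By \eqref{eq:numbers} and Lemma~\ref{lem:ricci} it is the sum of
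\begin{align*}
H_1&=4\g{\eta+k\eta^*,T\eta}+4\g{y,T\eta-m(\eta-\tfrac54\eta^*)},\\
H_2&=|\db\eta|^2-|\partial\eta|^2-4(Ru)\re\partial\eta+4m'u\im\partial(t'\eta^*-\eta),\\
H_3&=(1+k)\Ric(\eta,\eta)+(1-k)\Ric(i\eta,i\eta).
\end{align*}
Substituting for $y$ and using $\lambda^2\leq8/9$ we find
\begin{align*}
H_1&=4|T\eta|^2+\tfrac\gamma3\g{T\eta,\eta^*}+(1-\gamma^2)\big(1-\tfrac{25}{16}\lambda^2\big)|\eta|^2\\
&\geq-\big(\tfrac{\gamma^2}{144}+\tfrac7{18}\big)|\eta|^2.
\end{align*}
Next write $\partial\eta=x_1+ix_2$ and $\bar\eta\,\partial\tau=p_1+ip_2$. By Lemma~\ref{lem:ricci}, $p_1=-\Ric(R,i\eta)$ and $p_2=\Ric(R,\eta)$. We have $\partial\eta^*=p_1+ip_2+\lambda(z_1+iz_2)$ with $z_1^2+z_2^2=|\db\eta|^2$. Eliminating $u$ and $Ru$ by \eqref{eq:eigen} and completing squares gives
\begin{align*}
H_2&=x_1^2+z_1^2+2tx_1(p_1+\lambda z_1)+x_2^2+z_2^2-2t'x_2(p_2+\lambda z_2)\\
&\geq-\frac{t^2p_1^2}{1-t^2\lambda^2}-\frac{t'^2p_2^2}{1-t'^2\lambda^2}\\
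&\geq-(1-k)\Ric_0(i\eta,i\eta)-(1+k)\Ric_0(\eta,\eta).
\end{align*}
The last step uses Lemma~\ref{lem:cs} and \eqref{eq:numbers}. Hence $H_2+H_3\geq\frac49|\eta|^2$, and
\[
H_1+H_2+H_3\geq\big(\tfrac1{18}-\tfrac{\gamma^2}{144}\big)|\eta|^2.
\]
It follows that $\eta=0$, and then $u=0$ by \eqref{eq:eigen}.
\end{proof}

\section{A Weitzenb\"ock formula on the symplectization}\label{S:weitz}

We first give a version of the Weitzenb\"ock formula which involves no Riemannian metric. We then specialize it to $\R\times M$ and prove that it is positive there.

\subsection{The identity}
On a 4--manifold, let $\omega$ be a closed 2--form, $E$ a Hermitian line bundle with a connection of curvature $-i\Omega$, and $\kappa$ an $E$-valued 2--form. A \emph{spinor} is a section $\psi=(a,b)$ of $W=\C\oplus E$. A real 1--form $B$ changes the connections on both summands by $-iB$. On spinors, $\nabla$, $\partial$, $\db$ and $T$ will refer to these twisted connections. Writing $\g{\cdot\wedge\cdot}$ for the real inner product combined with the wedge product, set
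\begin{align*}
\Theta(\psi)&=(|a|^2-|b|^2)\,\omega+2\g{b,\kappa a},\\
\Xi&=\omega\wedge\big(\g{ia,\nabla a}-\g{ib,\nabla b}\big)+2\g{ib,\kappa\wedge\nabla a},\\
\E&=\omega\wedge\big(\g{i\nabla a\wedge\nabla a}-\g{i\nabla b\wedge\nabla b}+|b|^2\Omega\big)\\
&\qquad+2\g{i\nabla b\wedge\kappa\wedge\nabla a}+2\g{ib,d\kappa\wedge\nabla a}.
\end{align*}
The two summands have curvatures $-i\,dB$ and $-i(dB+\Omega)$, so the Leibniz rule gives
\begin{equation}\label{eq:identity}
\E=dB\wedge\Theta(\psi)+d\Xi.
\end{equation}
Notice that $\E$ is a quadratic form in $(\nabla\psi,b)$. The undifferentiated component $a$ does not appear in it.

\subsection{The symplectization}
On $\R\times M$, with coordinate $s$ on $\R$ and volume form $dV=ds\wedge\vol$, take $E=\xi$ and $\omega=d(e^s\alpha)$. Let $\vartheta=e^1+ie^2$ be the projection to $\xi$, seen as a $\xi$-valued 1--form. Given a constant $p\geq1$ and a section $\nu$ of $\xi^2$ with $|\nu|<1$, put
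\begin{equation}\label{eq:kappa}
\kappa=e^s\big(i\,ds\wedge\vartheta-\alpha\wedge(p\vartheta-\nu\bar\vartheta)\big).
\end{equation}
Then
\begin{equation}\label{eq:Theta}
\Theta(\psi)=e^s(ds\wedge q+{*cq}),\qquad q=(|a|^2-|b|^2)R-2i\bar ab,
\end{equation}
where $c(uR+X)=2uR+pX+\nu\bar X$. Given also a real function $h$ on $M$, we add the 3--form $e^sh|b|^2\vol$ to $\Xi$ and its differential to $\E$. This preserves \eqref{eq:identity}. Finally define
\[
D\psi=\big(-2Ta+p\,\partial b+\db(\bar\nu b),\ \ 2Tb-p\,\db a-\nu\,\partial a-hb\big).
\]
This is a self-adjoint elliptic operator on $M$, and $D\psi$ too depends only on $(\nabla\psi,b)$.

\begin{lemma}\label{lem:E}
We have $2\E=e^s\big(Q-4\g{\nabla_s\psi,D\psi}\big)dV$, where
\begin{align*}
Q&=Q_0+4\g{b,(\nu-\tau)\partial a+(p-1)\db a}+2(\sigma+h)|b|^2,\\
Q_0&=|\partial a|^2-|\db a|^2+|\db b|^2-|\partial b|^2+4\g{\db a,Tb}+4\g{\partial b,Ta}.
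\end{align*}
\end{lemma}

\begin{proof}
The covariant differential of $\vartheta$ is $\alpha\wedge A\vartheta=i\alpha\wedge(\vartheta-\tau\bar\vartheta)$, and $\bar\vartheta\wedge\vartheta=2ie^1\wedge e^2$. Hence
\[
d\kappa=e^s\big(ds\wedge\alpha\wedge((1-p)\vartheta+(\nu-\tau)\bar\vartheta)+i(\partial\nu)\vol\big).
\]
For $u=a$ or $b$ we have $\nabla u=(\nabla_su)ds+i(Tu)\alpha+\frac12(\partial u)\vartheta+\frac12(\db u)\bar\vartheta$. Omitting a common factor $e^sdV$, we get $\omega\wedge\Omega=\sigma$ and
\begin{align*}
\omega\wedge\g{i\nabla u\wedge\nabla u}&=\tfrac12|\partial u|^2-\tfrac12|\db u|^2+4\g{\nabla_su,Tu},\\
\g{i\nabla b\wedge\kappa\wedge\nabla a}&=\g{\db a,Tb}+\g{\partial b,Ta}\\
&\qquad+\g{\nabla_sb,p\db a+\nu\partial a}-\g{\nabla_sa,p\partial b+\bar\nu\db b},\\
\g{ib,d\kappa\wedge\nabla a}&=\g{b,(\nu-\tau)\partial a+(p-1)\db a-(\partial\nu)\nabla_sa},\\
d(e^sh|b|^2\vol)&=h|b|^2+2h\g{\nabla_sb,b}.
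\end{align*}
Adding these with the coefficients they have in $\E$ proves the lemma.
\end{proof}

\subsection{Positivity}

\begin{proposition}\label{prop:positive}
Take $p=1$, $\nu=\frac34\tau$ and $h=1-\frac{15}{16}\lambda^2$. At every point, $Q$ is positive definite, as a form in $b$ and the first derivatives of $\psi$ along $M$, on the subspace where $D\psi=0$.
\end{proposition}

\begin{proof}
Use $D\psi=0$ to eliminate $Ta$ and $Tb$. Then $Q=Q_a+Q_b+2\sigma|b|^2$ with
\begin{align*}
Q_a&=|\partial a|^2+|\db a|^2+2\g{\db a,\nu\partial a+hb}-\g{b,\tau\partial a}+2h|b|^2,\\
Q_b&=|\partial b|^2+|\db b|^2+2\g{\partial b,\bar\nu\db b+\overline{\partial\nu}\,b}.
\end{align*}
Setting $U=\partial a-\frac54\bar\tau b$ and $V=\db a+b$, we have
\[
Q_a=|U|^2+|V|^2+2\g{V,\nu U}+\big(1-\tfrac{25}{16}\lambda^2\big)|b|^2\geq-\tfrac7{18}|b|^2.
\]
Since $|\partial\tau|^2=\Ric(R,e_1)^2+\Ric(R,e_2)^2$, completing squares and applying Lemma~\ref{lem:cs} with $t=3/4$ gives
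\[
Q_b\geq-\frac{|\partial\nu|^2}{1-|\nu|^2}|b|^2\geq-\sum_j\Ric_0(e_j,e_j)|b|^2=\big(\tfrac49-2\sigma\big)|b|^2.
\]
Thus $Q\geq\frac1{18}|b|^2$. When $b=0$, the forms $Q_a$ and $Q_b$ are positive definite because $|\nu|<1$.
\end{proof}

\section{Counting monopoles}\label{S:count}

Let $(Z,\omega)$ be a connected symplectic 4--manifold which is the union of $\big((-\infty,3]\times M,d(e^s\alpha)\big)$ and a compact piece, the \emph{cap}. We call $\{s\leq0\}$ the \emph{end}, and denote by $K$ the closure of its complement. The letter $C$ stands for positive constants.

\subsection{The equations}\label{ss:equations}
On the end we take $p,\nu,h$ as in Proposition~\ref{prop:positive}, so that $c=c_{3/4}$, and we use the elliptic operator
\[
\DD_B=\epsilon\nabla_s+D
\]
for a small constant $\epsilon>0$. Where $\DD_B\psi=0$, Lemma~\ref{lem:E} gives
\[
2\E=e^s\big(Q+\tfrac4\epsilon|D\psi|^2\big)dV.
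\]
For small $\epsilon$ this is positive definite in $(\nabla\psi,b)$ by Proposition~\ref{prop:positive}.

We extend these data over $K$. There we only ask that $\E$ be positive definite in $\nabla\psi$ when $b=0$ and $\DD_B\psi=0$. Letting $p,\nu,h$ depend on $s$ adds only terms with a factor $b$ to the formula of Lemma~\ref{lem:E}.

For $0\leq s\leq1$, cut off $\nu$ and $h$ to zero and increase $p$ to $2$. When $b=0$ and $D\psi=0$,
\[
Q_0=|\partial a|^2+|\db b|^2+(2p-1)(|\db a|^2+|\partial b|^2)+2\g{\db a,\nu\partial a}+2\g{\partial b,\bar\nu\db b}
\]
is positive definite. So our requirement holds if $\epsilon$ was chosen small enough.

For $1\leq s\leq2$, keep $(p,\nu,h)=(2,0,0)$ and increase $\epsilon$ to $4$. Here $Q_0=2|\nabla^M\psi|^2-\frac12|D\psi|^2$, where $\nabla^M$ is the derivative along $M$, so the requirement still holds.

For $s\geq2$ we have $\kappa=ie^s(ds+2i\alpha)\wedge\vartheta$. This is a $(2,0)$-form for the $\omega$-compatible almost complex structure with $J\partial_s=R/2$ and $J|_\xi=i$, and $\kappa\wedge\bar\kappa=2\omega\wedge\omega$. In the associated almost K\"ahler metric, the symbol of $\DD_B$ is a multiple of a Clifford multiplication $\mathrm{cl}$, and the part of $\E$ quadratic in $\nabla\psi$ is
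\begin{equation}\label{eq:top}
\big(|\nabla\psi|^2-|\mathrm{cl}(\nabla\psi)|^2\big)\vol_Z.
\end{equation}
Extend $J$ compatibly over the cap. Extend $E$ as the anticanonical bundle and $\kappa$ as the tautological $E$-valued $(2,0)$-form, with the same normalization, and extend the connection on $E$ arbitrarily. The pointwise linear algebra is the same as for $2\leq s\leq 3$. So $W$ is the positive spinor bundle of the canonical spin$^c$ structure, \eqref{eq:top} remains valid, and we extend $\DD_B$ as a positive multiple of $\mathrm{cl}\circ\nabla$.

Let $\rho$ be a positive function equal to $e^{s/2}$ on the end. We have arranged that, wherever $\DD_B\psi=0$,
\begin{equation}\label{eq:coercive}
\E\geq C^{-1}\rho^2\big(|\nabla\psi|^2+|b|^2\big)-C\,\mathbf 1_K|b|^2,
\end{equation}
and in general
\begin{equation}\label{eq:flux}
|\Xi|\leq C\rho^2|\psi|\big(|\nabla\psi|+|b|\big).
\end{equation}
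Norms here refer to the following metric. By \eqref{eq:Theta}, the values of $\Theta$ span a rank three bundle $\Lambda^+$ of 2--forms which contains $\omega$ and on which the wedge product is positive definite. It is therefore the bundle of self-dual forms of a conformal class. We pick a metric in this class which is translation invariant on the end and almost K\"ahler on the cap.

For a constant $r>0$, consider the equations
\begin{equation}\label{eq:SW}
\DD_B\psi=0,\qquad d^+B=-r\big(\Theta(\psi)-\omega\big).
\end{equation}
They have the \emph{trivial solution} $B=0$, $\psi=\psi_0=(1,0)$.

On the cap these are perturbed Seiberg--Witten equations, as in \cite{Ta}, up to a term of order zero in the Dirac operator. Indeed, for any metric and spin$^c$ connection the Lichnerowicz formula is an identity of the form \eqref{eq:identity}, with top order part \eqref{eq:top} and with the usual quadratic map in the place of $\Theta$. The curvature term in such an identity is determined by its top order part, so the two quadratic maps agree.

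Extend $s$ to a smooth function on $Z$ and write $L^2_{k,\delta}=e^{\delta s}L^2_k$. For $\delta>0$ its elements decay on the end. We put $\phi=\rho\psi$ and require
\[
(B,\phi)\in L^2_{3,\delta}.
\]
The gauge group consists of the maps $u\colon Z\to S^1$ with $u^{-1}du\in L^2_{3,\delta}$. It acts freely on the configurations with $\psi\not\equiv0$. In the variables $(B,\phi)$, the equations on the end are translation invariant except for the decaying term $r\omega$. So for all small $\delta>0$ they define a Fredholm section over the space of gauge classes with $\psi\not\equiv 0$; see \cite{LM} and \cite[Chapter~4]{Ni}. We will first fix $r$ large and then $\delta$ small.

We shall use Hardy's inequality in the following form. If $w(s)>0$ satisfies $w'\geq w/2$ and $\int_{s\leq 0} w|f|^2<\infty$, then
\begin{equation}\label{eq:hardy}
\int_{s\leq0}w|f|^2\leq C\int_{s\leq-1}w|\nabla_sf|^2+C\int_{-2\leq s\leq0}w|f|^2,
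\end{equation}
with $C$ independent of $w$. It follows by integrating $\partial_s(w|\chi f|^2)$ for a cutoff function $\chi$.

\subsection{The trivial solution}

\begin{lemma}\label{lem:unique}
For large $r$, every solution of \eqref{eq:SW} is gauge equivalent to the trivial one.
\end{lemma}

\begin{proof}
The forms $\Xi$ and $B\wedge\omega$ decay on the end. So \eqref{eq:identity} gives
\[
\int_Z\E=\int_ZdB\wedge(\Theta(\psi)-\omega)=-r\int_Z|\Theta(\psi)-\omega|^2.
\]
On $K$, the last integrand is comparable to
\[
(1-|a|^2+|b|^2)^2+4|a|^2|b|^2\geq(1-|a|^2)^2+|b|^2.
\]
For large $r$ this absorbs the negative term in \eqref{eq:coercive}. We conclude that $b=0$, $\nabla a=0$ and $|a|=1$. Thus $a$ is the required gauge transformation.
\end{proof}

Uniqueness would be of no use if the trivial solution were obstructed. This is what the spectral gap rules out.

\begin{lemma}\label{lem:regular}
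For large $r$ and small $\delta>0$, the linearization of \eqref{eq:SW} at the trivial solution is an isomorphism modulo gauge.
\end{lemma}

\begin{proof}
By ellipticity, $B\mapsto\DD_B\psi_0$ is an isomorphism of real vector bundles of rank four. So for each section $v=(u,b)$ of $\R\oplus E\subset W$ there is a unique 1--form $B(v)$ solving the linearized Dirac equation $\DD_0v+\DD_{B(v)}\psi_0=0$. The derivative of $\Theta$ at $\psi_0$ is $\Theta'(v)=2u\omega+2\g{b,\kappa}$. It maps $\R\oplus E$ isomorphically onto $\Lambda^+$, and $|\Theta'(v)|$ is comparable to $\rho^2|v|$. The linearized curvature equation is given by the second order operator
\[
Pv=d^+B(v)+r\Theta'(v).
\]

Let $v$ have compact support. Integrate \eqref{eq:identity} for the configuration $(tB(v),\psi_0+tv)$ and take the coefficient of $t^2$. This shows that $\int dB(v)\wedge\Theta'(v)$ is the integral of the quadratic form $\E$ evaluated on $(du-iB(v),\nabla b,b)$. These data satisfy the Dirac equation, so \eqref{eq:coercive} applies to them. For large $r$, using \eqref{eq:hardy} to control $u$, we obtain
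\begin{equation}\label{eq:garding}
\int_ZPv\wedge\Theta'(v)\geq C^{-1}\|\rho v\|^2_{L^2_1}.
\end{equation}
After one integration by parts, the bilinear form $\int Pv\wedge\Theta'(v')$ is bounded for the same norm.

\emph{Injectivity.} Write an element of the kernel as $(B,v+if\psi_0)$ with $f$ real. Then $B-df=B(v)$ and $Pv=0$. So $v=0$ by \eqref{eq:garding}, and the element is the infinitesimal gauge transformation $(df,if\psi_0)$.

\emph{Surjectivity.} The cokernel consists of solutions in $L^2_{0,-\delta}$ of the formally adjoint equation. By a cutoff argument, these are orthogonal to every smooth compactly supported right hand side for which the linearized equations have a solution in $L^2_{0,\delta}$. It is therefore enough to find such a solution for every such right hand side. Subtracting the image of a compactly supported 1--form, we may assume that the right hand side is a self-dual form $\mu$, with no spinor component.

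Coercivity \eqref{eq:garding} persists when $P$ is conjugated by $e^{\delta s}$ for small $\delta$. The Lax--Milgram theorem gives $v$ with $Pv=\mu$ and $\rho v\in L^2_{1,\delta}$. This $v$ is smooth, since \eqref{eq:garding} makes $P$ elliptic. The form $B=B(v)$ satisfies
\[
e^{(1/2-\delta)s}B\in L^2,\qquad e^{-s/2}d^+B\in L^2.
\]
It may grow on the end. We show that it decays after a change of gauge.

Let $L=L_{3/4}$. On the end write $B=df+\beta+z\,ds$, where for each $s$ the 1--form $\beta$ on $M$ is orthogonal to $\ker L$ and the function $z$ has mean zero. The part of $f$ with mean zero comes from projecting $B$ to $\ker L$, and the mean of $f$ is a primitive of the mean of $B(\partial_s)$. Hence $e^{(1/2-\delta)s}f\in L^2$. For any vector $q$ on $M$,
\[
dB\wedge(ds\wedge q+{*cq})=\g{c(\partial_s\beta+L\beta-d_Mz),q}\,dV.
\]
So $\partial_s\beta+L\beta-d_Mz\in e^{s/2}L^2$. Now $d_Mz$ lies in $\ker L$ and the other two terms are orthogonal to it. Therefore both $z$ and $y:=\partial_s\beta+L\beta$ lie in $e^{s/2}L^2$.

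Expand in eigenfields of $L$, so that $\beta_j'+m_j\beta_j=y_j$. If $m_j>0$, then $m_j>1/2$ by Proposition~\ref{prop:gap}. The homogeneous solution $e^{-m_js}$ then grows too fast to occur, and
\[
\beta_j(s)=\int_{-\infty}^se^{-m_j(s-s')}y_j(s')\,ds'.
\]
If $m_j<0$, then
\[
\beta_j(s)=e^{-m_js}\beta_j(0)-\int_s^0e^{-m_j(s-s')}y_j(s')\,ds'.
\]
For $\delta$ less than $1/2$ and $\min|m_j|$, Young's inequality gives $\beta\in L^2_{0,\delta}$. Extending $f$ over $Z$, we obtain the solution $\big(B-df,\rho(v-if\psi_0)\big)\in L^2_{0,\delta}$.
\end{proof}

\subsection{Changing the equations on the cap}
By a \emph{modification} of \eqref{eq:SW} we mean a system obtained by deforming the metric, the Clifford multiplication, the order zero part of the Dirac operator and the perturbation $r\omega$, all within a compact subset of the interior of the cap. There it is still a perturbed Seiberg--Witten system, with curvature equation $d^+B=-r\Theta(\psi)+\mu$ for some self-dual form $\mu$.

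\begin{lemma}\label{lem:compact}
For small $\delta>0$, the solutions of any compact family of modifications form a compact set modulo gauge. Moreover, the $L^4$ norm of $\phi$ on a small ball, and its $L^4$ norm on the end, are bounded in terms of the equations near that ball, respectively near the end.
\end{lemma}

\begin{proof}
Near each point we have an identity \eqref{eq:identity}, either the one constructed above or the Lichnerowicz formula. For solutions its terms satisfy
\begin{gather*}
\E\geq C^{-1}|\nabla\phi|^2-C|\phi|^2,\qquad|\Xi|\leq C|\phi|(|\nabla\phi|+|\phi|),\\
dB\wedge\Theta(\psi)\leq-C^{-1}|\phi|^4+C|\phi|^2,
\end{gather*}
uniformly along the end. Multiplying by the square of a cutoff function $\chi$ and integrating gives
\begin{equation}\label{eq:cacc}
\int\chi^2\big(|\nabla\phi|^2+|\phi|^4\big)\leq C\int\big(\chi^2+|d\chi|^2\big)|\phi|^2.
\end{equation}
Replacing $\chi$ by $\chi^2$ and using the Cauchy--Schwarz inequality, we get uniform local bounds for $\phi$ in $L^4$ and for $\nabla\phi$ in $L^2$.

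By the Kato and Sobolev inequalities, \eqref{eq:cacc} also bounds the $L^4$ mean of $|\phi|$ on any small ball by a fixed multiple of its $L^2$ mean on the double ball. Such a reverse H\"older inequality improves itself, by Gehring's lemma \cite[Chapter~V]{Gi}. So there is an exponent $n>4$ for which the $L^n$ norm of $\phi$ on a ball of fixed size is at most $C$ times its $L^2$ norm on a larger ball.

Next we prove decay. Let $w=\chi\min(e^{-4\delta s},N)$, where $\chi$ is supported in the end and equals $1$ for $s\leq-1$. Multiply \eqref{eq:identity} by $w$ and integrate. On the end,
\[
dB\wedge\Theta=r(\omega-\Theta)\wedge\Theta\leq\tfrac r4\,\omega\wedge\omega\leq Ce^{2s}.
\]
So \eqref{eq:coercive}, \eqref{eq:flux} and the local bounds give
\[
\int_{s\leq-1}we^s\big(|\nabla\psi|^2+|b|^2\big)\leq C+C\delta\int_{s\leq-1}we^s\big(|\nabla\psi|^2+|\psi|^2\big).
\]
Here the constant multiplying $\delta$ depends only on the data on the end. For small $\delta$ the last term is absorbed by means of \eqref{eq:hardy}. Letting $N\to\infty$, we find that $\phi$ is bounded in $L^2_{0,2\delta}$. By the local estimates, $e^{-2\delta s}\phi$ is then bounded in $L^n$ as well. This proves the second assertion and bounds $e^{-2\delta s}d^+B$ in $L^2\cap L^{n/2}$.

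The rest is standard. Choose a gauge with $d^*B=0$. The decaying kernel of $d^*+d^+$ is isomorphic to $H^1(Z;\R)$, and the component of $B$ in it can be bounded by a further gauge transformation. So $e^{-2\delta s}B$ is bounded in $L^2_1\cap L^{n/2}_1$. Since $n>4$, elliptic bootstrapping bounds $(B,\phi)$ in $L^2_{4,2\delta}$, which embeds compactly in $L^2_{3,\delta}$.
\end{proof}

\begin{proposition}\label{prop:exist}
If $b^+(Z)\geq2$, then every modification of \eqref{eq:SW} has a solution.
\end{proposition}

\begin{proof}
Suppose some modification has none, and join it to \eqref{eq:SW} by a path of modifications. A solution with $\psi\equiv0$ can exist only if the perturbation is orthogonal to the self-dual $L^2$ harmonic forms. These form a space of dimension $b^+(Z)$ \cite{APS}. So a generic path has no such solutions.

The solutions along the path are then the zero set of a Fredholm section, and this set is compact by Lemma~\ref{lem:compact}. It is empty at one end of the path. At the other it is a single regular point, by Lemmas~\ref{lem:unique} and~\ref{lem:regular}. A generic small perturbation of the section away from the two ends produces a compact 1--manifold with exactly one boundary point, which is impossible.
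\end{proof}

\section{The Ricci sphere theorem}\label{S:proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We pass to the universal cover, which is closed by Myers' theorem and diffeomorphic to $S^3$ by \cite{Ha}. By \cite{El} it remains to prove that $\xi$ is tight. Suppose it is overtwisted.

Then $M$ contains a Legendrian unknot with Thurston--Bennequin invariant $tb=1$ and nonzero rotation number. Indeed, the boundary of an overtwisted disk has $tb=0$ and odd rotation number, and we may take the connected sum of the boundaries of two disjoint such disks, each oriented to have positive rotation number. Choose also two Legendrian $(2,5)$ torus knots with $tb=3$, in disjoint Darboux balls away from this unknot.

Attach Weinstein handles \cite{We} to $(-\infty,3]\times M$ along the three knots. A handle has framing $tb-1$, and $c_1$ evaluates on the corresponding homology class as the rotation number \cite{Go}. Every closed contact 3--manifold has a concave symplectic filling \cite{EH}, and we use one to close off the new boundary. The result is a manifold $Z$ as in Section~\ref{S:count}. The torus knots give two orthogonal classes of square $2$, so $b^+(Z)\geq2$. The unknot gives an embedded sphere $\Sigma$ in the interior of the cap with
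\[
\Sigma\cdot\Sigma=0,\qquad c_1(E)\cdot\Sigma\neq0.
\]

We now construct a modification without solutions by stretching a neck, as in \cite{KM94}. A tubular neighborhood of $\Sigma$ has boundary $S^1\times S^2$. Deform the metric so that it contains a product neck $N_\ell=[0,\ell]\times S^1\times S^2$ along this boundary, with $S^2$ round. On the neck, use a connection on $\det W=E$ pulled back from $S^1\times S^2$, with curvature $-i\Omega_0$. Use its spin$^c$ Dirac operator there, and the perturbation $\mu=-\frac12\Omega_0^+$. Keep all data outside $N_\ell$ independent of $\ell$. Extend $-i\Omega_0$, independently of $\ell$, to the curvature of a connection on $E$ which is flat on the end of $Z$.

Suppose $(B,\psi)$ is a solution and put $F=\Omega_0+2dB$. On the neck $F^+=-2r\Theta(\psi)$, so the equations there are the unperturbed ones. The neck has positive scalar curvature. Integrating the Lichnerowicz formula against a function which cuts off near its two boundary components, and using the local bounds there, we get $\int_{N_\ell}|F^+|^2\leq C$. Lemma~\ref{lem:compact} bounds $\int|F^+|^2$ over the rest of $Z$. Also $\int_ZF\wedge F=\int_Z\Omega_0\wedge\Omega_0$ does not depend on $\ell$. Thus
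\[
\int_Z|F|^2=2\int_Z|F^+|^2-\int_ZF\wedge F\leq C
\]
with $C$ independent of $\ell$. But $F$ has the nonzero integral $2\pi\,c_1(E)\cdot\Sigma$ over every sphere $\{\mathrm{pt}\}\times S^2$ in the neck, so $\int_Z|F|^2\geq\ell/C$. Hence there are no solutions for large $\ell$. This contradicts Proposition~\ref{prop:exist}.
\end{proof}

\subsection{Comparison with pinching}
The hypotheses of \cite{EKM,GH} do not mention $\theta'$, so it takes a short argument to see that they imply ours.

\begin{proposition}\label{prop:pinch}
A compatible metric on a closed 3--manifold whose sectional curvature is positive and $1/4$-pinched satisfies $\Ric\geq\frac1{18}\theta'^2g$.
\end{proposition}

\begin{proof}
Scale so that $\theta'=2$. We only use that $\frac15\Lambda g\leq\Ric\leq\Lambda g$ for some $\Lambda>0$. If $\lambda\leq2/3$ at some point, then $\Lambda\geq2-2\lambda^2\geq10/9$ and we are done.

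Otherwise $\lambda>2/3$ everywhere, and $\nabla\tau=(d\log\lambda+i\varpi)\tau$ for a real 1--form $\varpi$ with $d\varpi=-2\Omega$. The eigenvalues of $\Ric|_\xi$ are $\sigma\pm|T\tau|$, so $\sigma>0$ and $|T\tau|\leq\frac23\sigma$. By Stokes' theorem,
\[
\int\sigma=\int\alpha\wedge\Omega=-\int\varpi(R)\leq\int\frac{|T\tau|}\lambda<\int\sigma,
\]
a contradiction.
\end{proof}

Let $c_*$ be the infimum of the constants $c$ for which $\Ric\geq c\,\theta'^2g$ forces a closed contact 3--manifold to be tight. Theorems~\ref{thm:main} and~\ref{thm:examples} show that
\[
0\leq c_*\leq\tfrac1{18},
\]
and Hozoori's conjecture predicts $c_*=0$. Our constant results from a compromise in the choice $\nu=\frac34\tau$. In Proposition~\ref{prop:positive}, the form $Q_a$ requires $\nu$ to be close to $\tau$ where $\lambda$ is close to $1$, while $Q_b$ requires $\partial\nu$ to be definitely smaller than $\partial\tau$. We do not know how to meet both requirements assuming only $\Ric>0$.

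\section{Examples}\label{S:examples}

\subsection{Metrics satisfying the Ricci bound}
The Berger metrics are compatible with $\xi_{\rm std}$. Scaled so that $\theta'=2$, they have $\tau=0$, and $\sigma$ is an arbitrary constant greater than $-2$. By Lemma~\ref{lem:ricci} their Ricci eigenvalues are $2,\sigma,\sigma$, and $\sec(\xi)=\sigma-1$. They satisfy \eqref{eq:hyp} for all $\sigma\geq2/9$. For $2/9\leq\sigma<1$ they have some negative sectional curvature, and as $\sigma\to\infty$ they collapse, with unbounded curvature.

\subsection{Overtwisted spheres}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
Given functions $q$ and $\lambda$ of $x\in(0,\ell)$ with $0\leq\lambda\leq1$, let $\alpha(x),\beta(x)$ be a basis of $(\R^2)^*$ solving
\[
\alpha'=2\beta,\qquad\beta'=q\beta-2\lambda\alpha.
\]
On $(0,\ell)\times\R^2$ we have $d\alpha=2\,dx\wedge\beta$, so $g=\alpha^2+dx^2+\beta^2$ is compatible with $\ker\alpha$ and $\theta'=2$. In the frame $R,e_1,e_2$ dual to $\alpha,dx,\beta$ one finds $\tau=-\lambda$ and $\nabla e_1=(q\beta+(1-\lambda)\alpha)e_2$. Put $k=-q'-q^2$. By Lemma~\ref{lem:ricci}, the nonzero entries of the Ricci tensor are
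\begin{align*}
\Ric(R,R)&=2(1-\lambda^2),&\Ric(R,e_2)&=\lambda'+2q\lambda,\\
\Ric(e_1,e_1)&=k-2(1-\lambda)^2,&\Ric(e_2,e_2)&=k-2(1-\lambda^2).
\end{align*}
So $\Ric\geq-\varepsilon g$ provided that
\begin{equation}\label{eq:toric}
k\geq2(1-\lambda^2),\qquad(\lambda'+2q\lambda)^2\leq\varepsilon\big(k-2(1-\lambda^2)+\varepsilon\big).
\end{equation}

Assume $\varepsilon<1$, set $\gamma=\varepsilon/50$, and choose $x_1$ with $\gamma(1-\gamma)\geq4x_1^2$. For $x_0$ small enough we can let $\lambda$ increase from $0$ to $1$ on $[2x_0,x_1]$ with $|x\lambda'|\leq\gamma$. Take $\lambda=0$ before this interval and $\lambda=1$ after it. Define $q$ as follows.
\begin{itemize}
\item On $(0,x_0]$ let $q=N\cot(Nx)$, where $Nx_0\in(1,\pi/2)$ is chosen so that $q(x_0)=\gamma/x_0$. Here $k=N^2>2$.
\item From $x_0$ on let $q=\gamma/x$, until $x>x_1$ and $q<\varepsilon/2$. Here $k=\gamma(1-\gamma)/x^2$ and $|\lambda'+2q\lambda|\leq3\gamma/x$.
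\item After that let $q=w'/w$, where $w$ is a concave, eventually constant continuation of $x^\gamma$. Here $k\geq0$ and $0\leq q<\varepsilon/2$.
\end{itemize}
Smooth $q$ near $x_0$, keeping $k>2$. Then \eqref{eq:toric} holds throughout. For large $\ell$, use these functions on $(0,\ell/2]$ and extend them by $q(\ell-x)=-q(x)$ and $\lambda(\ell-x)=\lambda(x)$. On a long middle interval $q=0$ and $\lambda=1$. There the metric is flat and the basis $\alpha,\beta$ rotates with speed $2$.

Near $x=0$ there are linear coordinates $(z,\varphi)$ on $\R^2$ in which
\[
\alpha=dz+2N^{-2}(1-\cos Nx)\,d\varphi,\qquad\beta=N^{-1}\sin(Nx)\,d\varphi.
\]
After dividing by the translation $X_0=2\pi\partial_\varphi$, both $\alpha$ and $g$ extend smoothly over the axis $x=0$. There is a corresponding translation $X_1$ at $x=\ell$. Changing $\ell$ rotates $X_1$ relative to $X_0$, so we may assume that they are independent. Dividing by the lattice they generate and adding the two axes gives a contact structure on $S^3$ with a compatible metric satisfying $\Ric\geq-\varepsilon g$.

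Finally, if the middle interval is longer than $\pi/2$, it contains a value $x_*$ where $\alpha(X_0)=0$. The disk $\{z=0,\ x\leq x_*\}$ is tangent to $\ker\alpha$ along its boundary, so the contact structure is overtwisted.
\end{proof}

\end{document}
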